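\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{oss}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Generic smoothness of free boundaries in the convex Alt--Phillips problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider non-negative solutions of $\Delta u=u^{\gamma-1}$ in a domain of $\R^n$, with $1<\gamma<2$. Their free boundaries may have singular sets of dimension as large as $n-1$. We prove that, for an open, dense and prevalent set of positive boundary data, the free boundary is a smooth hypersurface. This holds in every dimension if $\gamma\leq 3/2$, and for every $\gamma$ if $n\leq 4$. In the same ranges we prove that blow-ups are unique. In the remaining cases, uniqueness of blow-ups is the only missing ingredient.
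\end{abstract}

\section{Introduction}

Free boundaries produced by variational problems need not be smooth. A basic instance is the problem of Alt and Phillips \cite{AP}, in which one minimises
\[J(u)=\int \tfrac12|\nabla u|^2+\tfrac1\gamma u^\gamma\]
among non-negative functions. The exponent $\gamma=1$ gives the obstacle problem. For $1<\gamma<2$ the energy is convex and its minimisers are the solutions of
\begin{equation}\label{eq:main}
\Delta u=u^{\gamma-1},\qquad u\geq 0.
\end{equation}
This is the standard model for a reaction of fractional order, in which $\{u=0\}$ is known as the dead core \cite{FP}.

Singularities occur in all dimensions. Put $\beta=\frac{2}{2-\gamma}$. For each $1\leq m\leq n$, a multiple of $(x_1^2+\dots+x_m^2)^{\beta/2}$ solves \eqref{eq:main}, and its free boundary consists of singular points. There are further homogeneous solutions, already in the plane (\cite{BBLT}, see also \cite{SY}), and no complete list is available.

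One may then ask whether singularities survive a small change of the data. For area-minimising hypersurfaces, Hardt--Simon \cite{HS} proved that in $\R^8$ they do not. This was extended up to $\R^{11}$ in \cite{CMS,CMSW}, and to isolated singularities of constant-mean-curvature minimisers by Bellettini--Leskas \cite{BL}. For the obstacle problem, generic smoothness was conjectured by Schaeffer \cite{Sch}. It was proved for $n=2$ by Monneau \cite{Mon}, for $n\leq4$ by Figalli--Ros-Oton--Serra \cite{FRS}, and for $n=5$ by Kim \cite{Kim}; see \cite{FT} for thin obstacles. In the non-convex range $\gamma<1$ of the Alt--Phillips problem, Fern\'andez-Real--Yu \cite{FY} showed that the singular set generically loses one dimension. All of these works use ordered families of solutions, and give smoothness only in low dimensions or for isolated singularities. For $1<\gamma<2$ we know of no earlier result on generic smoothness.

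\medskip

Our goal is to prove the counterpart of Schaeffer's conjecture for \eqref{eq:main}. We first fix the terminology. Let $\Omega\subset\R^n$, $n\geq2$, be a smooth bounded domain. Let $X=C^\ell(\partial\Omega)$ for some $\ell\in\{0,1,\dots,\infty\}$, and let $X_+$ be the set of strictly positive elements of $X$. For $g\in X_+$ we write $u^g$ for the solution with boundary values $g$.

A \emph{blow-up} of a solution $u$ at $x\in\partial\{u>0\}$ is a subsequential limit, as $r\to0$, of
\[u_{x,r}(y)=r^{-\beta}u(x+ry).\]
The point $x$ is \emph{regular} if some blow-up has the form $c_\gamma(y\cdot e)_+^\beta$, with $|e|=1$ and $c_\gamma^{\gamma-2}=\beta(\beta-1)$. Otherwise it is \emph{singular}. Near regular points the free boundary is a $C^\infty$ hypersurface.

A Borel set $A\subset X$ is \emph{shy} if some compactly supported probability measure gives zero mass to every translate of $A$; its complement is then called prevalent. Shy sets have empty interior, and countable unions of shy sets are shy \cite{HSY}.

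\begin{thm}\label{thm:main}
Assume that
\begin{equation}\label{eq:H}
1<\gamma\leq \tfrac32 \ \text{ and } n\geq2,\qquad\text{or}\qquad 1<\gamma<2\ \text{ and } 2\leq n\leq4 .
\end{equation}
The set of $g\in X_+$ for which $u^g$ has a singular point is closed in $X_+$, nowhere dense and shy. For every other $g\in X_+$ the free boundary of $u^g$ is a compact (possibly empty) $C^\infty$ hypersurface.
\end{thm}

The theorem covers, for instance, the equation $\Delta u=\sqrt u$ in all dimensions. Its perturbative part does not require \eqref{eq:H}.

\begin{thm}\label{thm:general}
Let $n\geq2$ and $1<\gamma<2$. Outside a meagre and shy set of $g\in X_+$, the solution $u^g$ has no singular point at which the blow-up is unique.
\end{thm}

\begin{oss}
Theorem \ref{thm:main} gives smooth approximation in the sense of \cite{HS,BL}. Under \eqref{eq:H}, any solution that is continuous on $\overline\Omega$ is the uniform limit of larger solutions with smooth free boundaries.
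\end{oss}

\begin{oss}
We do not settle the case $n\geq5$, $\frac32<\gamma<2$. The restriction enters only through Lemma \ref{lem:rigid}. We also make no claim about almost every member of a \emph{prescribed} monotone family, which is the form of genericity used in \cite{FRS,FY}.
\end{oss}

To pass from Theorem \ref{thm:general} to Theorem \ref{thm:main} we establish the following result, which is of independent interest. We write $P_e(y)=c_\gamma|y\cdot e|^\beta$.

\begin{thm}\label{thm:unique}
Let $x$ be a singular point of a solution $u$ of \eqref{eq:main}.
\begin{itemize}
\item[(i)] If \eqref{eq:H} holds, the blow-up at $x$ is unique.
\item[(ii)] For any $n\geq 2$ and $1<\gamma<2$ there is $\theta_0=\theta_0(n,\gamma)>0$ such that, if some $P_e$ is a blow-up at $x$, then $u(x+y)=P_e(y)+O(|y|^{\beta+\theta_0})$.
\end{itemize}
\end{thm}

We now outline the proofs. The starting point is the singular maximum principle of \cite[Proposition 4.1]{BL}, whose proof builds on \cite[Lemma 1.20]{HS}. If two ordered minimisers shared a singular point, their rescaled difference would converge to a positive Jacobi field on the tangent cone. The behaviour of this field at the vertex would be incompatible with the spectrum of the link. A positive field, however, tests only the first eigenvalue. It imposes one condition, while a singular point is free to move in $n$ directions.

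We therefore run the argument on solutions that are not ordered. Given two solutions, we translate their singular points to the origin. The difference is then $O(|x|^\beta)$, so it cannot be close to a Jacobi field made of modes of degree less than $\beta$. Every singular cone other than $P_e$ has at least $n+1$ such modes, and all of them can be excited from $\partial\Omega$. It follows that, along a suitable $(n+1)$-dimensional space of perturbations, the datum is a Lipschitz function of the position of the singular point. Singular data thus form a null set. For $P_e$ we use Theorem \ref{thm:unique}(ii) and compare $2n$ modes with the $2n-1$ parameters $(x,e)$. The idea of weighing unstable modes against symmetries appears, for other problems, in \cite{CM,CLW}.

For Theorem \ref{thm:unique} we apply the same growth estimates to the derivatives of $u$. They show that $u$ is translation invariant along a fixed subspace, up to a power of the scale. The {\L}ojasiewicz--Simon inequality then applies on the orthogonal slice.

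\section{Solutions and their linearisation}

We set $\sigma=\gamma-1\in(0,1)$, so that $\beta>2$ and $\beta\sigma=\beta-2$. Solutions are subharmonic, of class $C^{2,\sigma}$, and smooth where positive. The maximum principle gives $\|u^g-u^{g'}\|_\infty\leq\|g-g'\|_\infty$. A \emph{cone} is a non-zero solution on $\R^n$ that is homogeneous of degree $\beta$. We use the following known facts.

\begin{itemize}
\item[(A)] (\cite{AP,FP}.) If $u\leq M$ is a solution in $B_2$, then $|\nabla u|^2\leq C(n,\gamma,M)\,u^\gamma$ in $B_1$. If $x\in\overline{\{u>0\}}$ and $B_r(x)$ lies in the domain, then $\sup_{B_r(x)}u\geq c(n,\gamma)r^\beta$.
\item[(B)] (By (A) and the monotonicity formula \cite{Wei}.) At a free boundary point the rescalings $u_{x,r}$ are precompact in $C^2_{\rm loc}$ as $r\to0$, and every blow-up is a cone.
\item[(C)] (\cite{AP,DS}, and \cite{RR,CT} for higher regularity.) There is $\eps_0(n,\gamma)>0$ such that, if $|u-c_\gamma(x\cdot e)_+^\beta|\leq\eps_0$ in $B_1$, then the free boundary in $B_{1/2}$ is a $C^\infty$ hypersurface consisting of regular points.
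\end{itemize}

Given a solution $u$, put $V=\sigma u^{\sigma-1}\in(0,\infty]$ and
\[Q(v,w)=\int\nabla v\cdot\nabla w+Vvw ,\]
with the convention $\infty\cdot0=0$. A \emph{Jacobi field} of $u$ is a function $v\in H^1_{\rm loc}$ such that $Vv^2\in L^1_{\rm loc}$ and $\Delta v=Vv$ in $\{u>0\}$. It vanishes a.e.\ on $\{u=0\}$. By (A), each derivative $\partial_eu$ is a Jacobi field.

\begin{oss}\label{oss:cutoff}
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. By (A), locally
\[|\nabla\chi(u/\eps)|^2\leq CV\,1_{\{\eps<u<2\eps\}}.\]
Hence $\chi(u/\eps)\phi\to\phi$ in the norm $Q$ for every compactly supported $\phi$ with $Q(\phi,\phi)<\infty$. In particular $Q(v,\phi)=0$ for such $\phi$ and every Jacobi field $v$.
\end{oss}

We say that $v$ is \emph{associated} to a pair of solutions $(u,u')$ if either $v$ is a constant multiple of $u-u'$, or $u=u'$ and $v$ is a Jacobi field of $u$.

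\begin{lem}\label{lem:compact}
Let $u_j,u_j'$ be solutions converging locally uniformly to $u$. Let $v_j$ be associated to $(u_j,u_j')$ and bounded in $L^2_{\rm loc}$. Then a subsequence of $v_j$ converges in $L^2_{\rm loc}$ to a Jacobi field of $u$.
\end{lem}

\begin{proof}
Put $M_j=\max(u_j,u_j')$. For $\eta\in C^1_c$ we have
\[\int|\nabla(\eta v_j)|^2+\sigma M_j^{\sigma-1}\eta^2v_j^2\leq\int v_j^2|\nabla\eta|^2 .\]
For Jacobi fields this follows from Remark \ref{oss:cutoff}. For differences it follows from the inequality $a^\sigma-b^\sigma\geq\sigma a^{\sigma-1}(a-b)$, valid for $a>b\geq0$.

A subsequence thus converges to some $v$, weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and a.e. Fatou's lemma gives $Vv^2\in L^1_{\rm loc}$. On compact subsets of $\{u>0\}$ we have $\Delta v_j=c_jv_j$ with $c_j\to V$ uniformly, so the equation passes to the limit.
\end{proof}

Now let $u=u^g$ with $g\in X_+$. Then $V$ is bounded in a collar of $\partial\Omega$. Let $\mathcal H$ be the Hilbert space of those $w\in H^1_0(\Omega)$ with $Q(w,w)<\infty$. Given $k\in C^\infty(\partial\Omega)$, choose a smooth extension $\bar k$ supported in the collar, and let $v_k$ be the element of $\bar k+\mathcal H$ that is $Q$-orthogonal to $\mathcal H$. By Remark \ref{oss:cutoff}, $v_k$ is the only Jacobi field in $H^1(\Omega)$ with boundary values $k$.

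\begin{lem}\label{lem:lin}
Let $g_j,g_j'\to g$ in $X_+$, and assume that $g_j-g_j'=s_jk_j$ with $s_j>0$ and $k_j\to k$ in $C^\infty(\partial\Omega)$. Then $(u^{g_j}-u^{g_j'})/s_j\to v_k$ in $L^2(\Omega)$.
\end{lem}

\begin{proof}
The quotients are uniformly bounded. In a fixed collar both solutions are bounded below, so the quotients have bounded Laplacians there. They are therefore bounded in $C^1$ near $\partial\Omega$. By Lemma \ref{lem:compact}, every subsequential limit is a Jacobi field in $H^1(\Omega)$ with boundary values $k$.
\end{proof}

\section{Cones, Jacobi operator, growth estimates}

Let $U$ be a cone and $S=S^{n-1}$, and write $\mu(\alpha)=\alpha(\alpha+n-2)$. The form
\[q(\phi)=\int_S|\nabla\phi|^2+V\phi^2\]
has discrete spectrum $0<\lambda_1\leq\lambda_2\leq\dots$. Its eigenfunctions $\phi_j$ form an orthonormal basis of $L^2(S\cap\{U>0\})$. We call the numbers $\alpha_j>0$ with $\mu(\alpha_j)=\lambda_j$ the \emph{degrees} of $U$, and we always count them with multiplicity.

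Each $|x|^{\alpha_j}\phi_j$ is a Jacobi field. Conversely, let $v$ be a Jacobi field in a ball centred at $0$. Testing against radial multiples of $\phi_j$ shows that $\int_Sv(r\,\cdot)\phi_j$ is a combination of $r^{\alpha_j}$ and $r^{2-n-\alpha_j}$. The second term is absent, because $V\geq c|x|^{-2}$ and $Vv^2$ is locally integrable. Hence
\begin{equation}\label{eq:expansion}
v=\sum_ja_j|x|^{\alpha_j}\phi_j,\qquad
\|v\|_r^2:=r^{-n}\int_{B_r}v^2=\sum_j\frac{a_j^2}{n+2\alpha_j}\,r^{2\alpha_j}.
\end{equation}

On $S\cap\{U>0\}$ the equation reads $U^{\sigma-1}=\mu(\beta)+\Delta_SU/U$. For $\phi$ supported in this set,
\[\int_S|\nabla\phi|^2+\frac{\Delta_SU}{U}\phi^2=\int_SU^2|\nabla(\phi/U)|^2\geq0.\]
Multiplying by $\sigma=1-2/\beta$ and using the cut-off of Remark \ref{oss:cutoff}, we obtain for all $\phi$
\begin{equation}\label{eq:lower}
q(\phi)\geq\frac2\beta\int_S|\nabla\phi|^2+(\beta-2)(\beta+n-2)\int_S\phi^2 .
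\end{equation}
Since $(\beta-2)(\beta+n-2)>\mu(\beta-2)$, \emph{every degree is larger than $\beta-2$}.

The convexity of cones is known (see \cite{Bon,WY}). We include a short proof along with the consequences that we need.

\begin{lem}\label{lem:cones}
Every cone is convex and is of one of the following types:
\begin{itemize}
\item[(a)] $c_\gamma(x\cdot e)_+^\beta$;
\item[(b)] $P_e$;
\item[(c)] up to a rotation, $U(z,y)=U_0(z)$ for $(z,y)\in\R^m\times\R^{n-m}$, where $2\leq m\leq n$, and $U_0>0$ and $D^2U_0>0$ on $\R^m\setminus\{0\}$.
\end{itemize}
\end{lem}

\begin{proof}
The function $\psi=\partial_{ee}U$ is continuous and homogeneous of degree $\beta-2$. It vanishes on $Z=\{U=0\}$, since $U$ vanishes there to order $\beta>2$. Outside $Z$,
\begin{equation}\label{eq:second}
-\Delta\psi+V\psi=\sigma(1-\sigma)U^{\sigma-2}(\partial_eU)^2\geq0 .
\end{equation}
Testing on $S$ with $\phi=(-\psi-\eps)_+$ gives $q(\phi)\leq\mu(\beta-2)\int_S(\phi^2+\eps\phi)$. Letting $\eps\to0$ and using \eqref{eq:lower}, we find $\psi\geq0$. So $U$ is convex and $Z$ is a convex cone. Convexity and homogeneity also give $\partial_eU\leq0$ for every $e\in Z$.

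Suppose that $Z$ is a linear subspace. Then $U$ is invariant along $Z$. If $Z$ is a hyperplane we get type (b), and otherwise we get type (c). The strict inequality $D^2U_0>0$ follows from \eqref{eq:second} and the strong maximum principle.

Otherwise, pick $e\in Z$ with $-e\notin Z$. The complement of $Z$ is invariant under $x\mapsto x-te$, $t\geq0$, and contains $-e$, so $S\setminus Z$ is connected. The function $-\partial_eU$ is a non-negative, non-zero eigenfunction, hence its eigenvalue is the first one and is simple. All derivatives of $U$ are then proportional. Thus $U$ depends on one variable and is of type (a).
\end{proof}

The \emph{rank} of a cone is the dimension of the span of its first derivatives. It is $1$ for types (a) and (b), and $m$ for type (c).

\begin{lem}\label{lem:count}
A cone of type (c) has at least $m+1$ degrees $\leq\beta-1$, and at least $n+1$ degrees $<\beta$. A cone of type (b) has at least $2n$ degrees $\leq\beta$; its lowest degree is $\beta-1$, with multiplicity two.
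\end{lem}

\begin{proof}
Consider type (c). The $m$ independent fields $\partial_{z_i}U_0$ have degree $\beta-1$. The first eigenvalue of $U_0$ on $S^{m-1}$ is simple and $m\geq2$, so the corresponding Jacobi field $\Phi_0(z)$ has degree $\alpha<\beta-1$. The functions
\[\Phi_0,\qquad\partial_{z_1}U_0,\dots,\partial_{z_m}U_0,\qquad y_1\Phi_0,\dots,y_{n-m}\Phi_0\]
are then $n+1$ independent Jacobi fields of $U$, of degrees $\alpha$, $\beta-1$ and $\alpha+1<\beta$.

For $P_{e_n}$, the Jacobi fields $(x_n)_\pm^{\beta-1}$ give the first eigenfunctions of the two hemispheres. The $2n-2$ Jacobi fields $x_i(x_n)_\pm^{\beta-1}$, $i<n$, have degree $\beta$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $U$ be of type (c), and assume that $\gamma\leq\frac32$ or $m\leq3$. Then the degree $\beta-1$ has multiplicity exactly $m$.
\end{lem}

\begin{proof}
Let $v$ be a homogeneous Jacobi field of degree $\beta-1$. Its difference quotients in $y$ are Jacobi fields, hence so is $\partial_{y_i}v$ by Lemma \ref{lem:compact}. This field has degree $\beta-2$, so it vanishes. We may therefore assume that $n=m$ and $U=U_0$.

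Let $\gamma\leq\frac32$, that is, $\beta\leq4$. The $(m+2)$-th eigenvalue of $-\Delta$ on $S^{m-1}$ is $2m$. By \eqref{eq:lower} and the min-max principle,
\[\lambda_{m+2}\geq(\beta-2)(\beta+m-2)+\frac{4m}{\beta}>(\beta-2)(\beta+m-2)+m-1=\mu(\beta-1).\]
Since $\lambda_1<\mu(\beta-1)$, the multiplicity is at most $m$.

If $m=2$, the eigenfunctions solve a second order ODE, so the multiplicity is at most $2$.

Let $m=3$. The map $\nabla U$ is a diffeomorphism of $\R^3\setminus\{0\}$, homogeneous of degree $\beta-1$. We can thus write $v=w(\nabla U)$, with $w$ smooth away from $0$ and homogeneous of degree one. Put $H=D^2U$. From $\Delta\nabla U=V\nabla U$ and Euler's identity for $w$, we get
\[\Delta v=\operatorname{tr}(H^2D^2w)+Vv.\]
Hence $\operatorname{tr}(H^2D^2w)=0$, and after division by $|H|^2$ this equation is uniformly elliptic. By \cite{HNY}, a $W^{2,2}_{\rm loc}$ solution of a uniformly elliptic equation $a^{ij}w_{ij}=0$ in $\R^3$ that is homogeneous of degree one is linear. So $v$ is a derivative of $U$.
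\end{proof}

The next statement is a three-annulus lemma of the kind introduced in \cite{Sim85}.

\begin{lem}\label{lem:three}
Let $\mathcal C$ be a compact set of cones, and let $\kappa>0$ not be a degree of any of them. There is $\eps>0$ with the following property. Let $v$ be associated to $(u,u')$ in $B_\rho$. Assume that for each $r\leq\rho$ both $u_{0,r}$ and $u'_{0,r}$ are within $\eps$, in $L^\infty(B_1)$, of one and the same element of $\mathcal C$. Then, for $r\leq\rho$,
\begin{equation}\label{eq:three}
\|v\|_{r/2}>2^{-\kappa}\|v\|_r\quad\Longrightarrow\quad\|v\|_{r/4}>2^{-\kappa}\|v\|_{r/2}.
\end{equation}
In particular, if $\|v\|_r=o(r^\kappa)$ as $r\to0$, then $\|v\|_{r/2}\leq2^{-\kappa}\|v\|_r$ for all $r\leq\rho$.
\end{lem}

\begin{proof}
Suppose that \eqref{eq:three} fails along a sequence with $\eps\to0$. Rescale to $r=1$ and normalise so that $\|v\|_{1/2}=1$. Lemma \ref{lem:compact} produces a Jacobi field $v$ of some $U\in\mathcal C$ with
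\[\|v\|_{1/2}=1,\qquad\|v\|_1\leq2^\kappa,\qquad\|v\|_{1/4}\leq2^{-\kappa}.\]
But no $\alpha_j$ equals $\kappa$, so \eqref{eq:expansion} gives $4^{-\kappa}\|v\|_1^2+4^\kappa\|v\|_{1/4}^2>2\|v\|_{1/2}^2$, a contradiction. The last assertion follows by iterating \eqref{eq:three}.
\end{proof}

\section{Uniqueness of blow-ups}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $x=0$ and $u_r=u_{0,r}$. The set $\mathcal C$ of blow-ups is compact and connected, it contains no cone of type (a), and $\operatorname{dist}(u_r,\mathcal C)\to0$. We assume that \eqref{eq:H} holds or that $\mathcal C$ contains a cone of type (b).

\medskip

\emph{Step 1}. We show that the rank is constant on $\mathcal C$. Let $U_j\to U$ in $\mathcal C$. Apply Lemma \ref{lem:compact} to homogeneous Jacobi fields of $U_j$ that are orthonormal in $L^2(B_1)$. It shows that, if $N$ degrees of $U_j$ converge, then their limits are $N$ degrees of $U$. Moreover $\operatorname{rank}U_j\geq\operatorname{rank}U$ for large $j$.

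If $U$ is of type (b), it has only two degrees $\leq\beta-1$, whereas a cone of type (c) has at least three. So type (b) is an open and closed condition in $\mathcal C$. If it occurs, all blow-ups are of type (b).

Otherwise \eqref{eq:H} holds and all blow-ups are of type (c). If $U$ has rank $m<n$, then Lemma \ref{lem:rigid} applies to $U$. The derivatives of $U_j$ have degree $\beta-1$, so $\operatorname{rank}U_j\leq m$ for large $j$. This bound is trivial if $m=n$. Thus the rank is locally constant, and it has a single value $m$ on $\mathcal C$.

If $m<n$, there is also $\theta\in(0,1)$ such that, for every $U\in\mathcal C$, the only degree in $[\kappa_-,\kappa_+]$ is $\beta-1$, where
\[\kappa_\pm=\beta-1\pm\theta .\]
For type (c), a failure of this would give in the limit a cone on which $\beta-1$ has multiplicity at least $m+1$. The cones of type (b) are all congruent, and for them we take $\theta=\theta_0(n,\gamma)$.

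\medskip

\emph{Step 2}. Let $m<n$ and consider the subspace
\[L=\{e\in\R^n:\|\partial_eu\|_r=O(r^{\kappa_+})\text{ as }r\to0\}.\]
Every blow-up is invariant along $L$, so $\dim L^\perp\geq m$. We will show that equality holds.

Choose $r_0$ so that Lemma \ref{lem:three} applies to Jacobi fields of $u$ in $B_{r_0}$, with both $\kappa_+$ and $\kappa_-$. Put $r_i=2^{-i}r_0$. Since $\|\partial_eu\|_r=O(r^{\beta-1})$, that lemma gives
\[\|\partial_eu\|_{r_{i+1}}\leq2^{-\kappa_-}\|\partial_eu\|_{r_i}\qquad\text{for all $e$ and $i$.}\]
Let $O_i$ be the set of unit vectors $e\in L^\perp$ such that $\|\partial_eu\|_{r_{i+1}}>2^{-\kappa_+}\|\partial_eu\|_{r_i}$. These sets are relatively open, and they increase with $i$ by \eqref{eq:three}. By the definition of $L$ they cover the unit sphere of $L^\perp$. Hence some $O_{i_0}$ is the whole sphere.

For $i\geq i_0$ the space $E_i=\{\partial_eu_{r_i}:e\in L^\perp\}\subset L^2(B_1)$ therefore has dimension $\dim L^\perp$. Each $v\in E_i$ satisfies
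\[\|v\|_{2^l}\leq2^{l\kappa_+}\|v\|_1\quad(0\leq l\leq i-i_0),\qquad\|v\|_{2^{-l}}\leq2^{-l\kappa_-}\|v\|_1\quad(l\geq0).\]
Along a subsequence $u_{r_i}\to U\in\mathcal C$, and orthonormal bases of $E_i$ converge to orthonormal Jacobi fields of $U$ on $\R^n$. By \eqref{eq:expansion}, these contain only degrees in $[\kappa_-,\kappa_+]$, so they are homogeneous of degree $\beta-1$. For type (c), Lemma \ref{lem:rigid} gives $\dim L^\perp=m$. For type (b), Lemma \ref{lem:count} gives $\dim L^\perp\leq2$.

\medskip

\emph{Step 3}. We exclude $\dim L^\perp=2$ for type (b), by the improvement of monotonicity familiar from the obstacle problem \cite{Caf}. Fix $b=1/(2c_\gamma)$. We claim that there is $\delta>0$ such that, for any solution $\tilde u$ and any vector $e$,
\begin{equation}\label{eq:mono}
b\tilde u-\partial_e\tilde u\leq\delta\ \text{ in }B_1\quad\Longrightarrow\quad\partial_e\tilde u\geq0\ \text{ in }B_{1/2}.
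\end{equation}
Given $p\in B_{1/2}$ with $\tilde u(p)>0$, let $\rho=|x-p|$ and $w=\partial_e\tilde u-b\tilde u+2^\beta\delta\rho^\beta$. In $\{\tilde u>0\}$,
\[-\Delta w+\sigma\tilde u^{\sigma-1}w=b(1-\sigma)\tilde u^\sigma+2^\beta\delta\big(\sigma\tilde u^{\sigma-1}\rho^\beta-\mu(\beta)\rho^{\beta-2}\big).\]
Where the last bracket is negative we have $\rho^{\beta-2}\leq C(n,\gamma)\tilde u^\sigma$. So the right-hand side is non-negative if $\delta$ is small. As $w\geq0$ on the boundary of $B_{1/2}(p)\cap\{\tilde u>0\}$, we get $w(p)\geq0$. This proves \eqref{eq:mono}.

If $\dim L^\perp=2$, the limit of $E_i$ is the entire eigenspace of $U=P_{e_*}$ of degree $\beta-1$. So there are vectors $e^i$ with $\partial_{e^i}u_{r_i}\to|x\cdot e_*|^{\beta-1}$ in $L^2(B_2)$. The functions $(bu_{r_i}-\partial_{e^i}u_{r_i})_+$ are subharmonic and tend to $0$ in $L^2(B_2)$, hence uniformly in $B_1$.

For a fixed large $i$, \eqref{eq:mono} then applies to $u_{r_i}$ and all $e$ near $e^i$. Since $u(0)=0$, it follows that $u(-te)=0$ for these $e$ and all small $t>0$. Every blow-up thus vanishes on an open set, which is false for type (b).

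\medskip

\emph{Step 4}. We now have $\dim L=n-m$ in all cases; if $m=n$ we set $L=\{0\}$ and $\theta=1$. Use coordinates $(z,y)\in L^\perp\times L$. Every blow-up vanishes exactly on $L$. So, for small $r$, $u_r$ is bounded above and below in a fixed neighbourhood of $S^{m-1}\times\{0\}$, with uniform bounds on all derivatives. Interior estimates show that $\partial_yu_r$ and its derivatives are $O(r^\theta)$ there.

Set $\phi(\tau,\omega)=r^{-\beta}u(r\omega,0)$, where $r=e^{-\tau}$ and $\omega\in S^{m-1}$. With $a=2\beta+m-2>0$,
\begin{equation}\label{eq:slice}
\ddot\phi-a\dot\phi=\nabla\mathcal F(\phi)+f,\qquad
\mathcal F(\phi)=\int_{S^{m-1}}\tfrac12|\nabla\phi|^2-\tfrac12\beta(\beta+m-2)\phi^2+\tfrac1\gamma\phi^\gamma .
\end{equation}
Here $\nabla\mathcal F$ is the $L^2$ gradient, and $f$ and its derivatives are $O(e^{-\theta\tau})$.

Let $m=1$. At each of the two points of $S^0$, the function $\psi=\phi-c_\gamma$ tends to $0$ and solves
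\[\ddot\psi-(2\beta-1)\dot\psi+(2\beta-2)\psi=O(\psi^2+e^{-\theta\tau}).\]
The characteristic roots are $1$ and $2\beta-2$, both positive. Integrating from $+\infty$ gives
\[\sup_{s\geq\tau}|\psi|\leq C\sup_{s\geq\tau}\psi^2+Ce^{-\theta\tau},\]
and therefore $\psi=O(e^{-\theta\tau})$. Since $|\partial_{y_i}u|$ is subharmonic, we also have $|\nabla_yu|\leq C|x|^{\kappa_+}$. Thus $u(z,y)=u(z,0)+O(|x|^{\beta+\theta})$, and (ii) follows.

Let $m\geq2$. We follow \cite{Sim83}; all norms are in $L^2(S^{m-1})$. By \eqref{eq:slice},
\[\frac{d}{d\tau}\Big(\mathcal F(\phi)-\tfrac12\|\dot\phi\|^2\Big)=-a\|\dot\phi\|^2+O(e^{-\theta\tau}).\]
Also $\dot\phi\to0$, because blow-ups are homogeneous. Hence $\mathcal F(\phi)$ has a limit $\mathcal F_\infty$, and
\[I(\tau):=\int_\tau^\infty\|\dot\phi\|^2+e^{-\theta\tau}\leq C|\mathcal F(\phi(\tau))-\mathcal F_\infty|+Ce^{-\theta\tau}.\]
The limit points of $\phi$ form a compact set of positive critical points of $\mathcal F$, and the integrand of $\mathcal F$ is analytic near them. The {\L}ojasiewicz--Simon inequality \cite[Theorem 3]{Sim83} gives $\vartheta\in(0,\frac12]$ such that
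\[|\mathcal F(\phi)-\mathcal F_\infty|^{1-\vartheta}\leq C\|\nabla\mathcal F(\phi)\|\qquad\text{for large }\tau.\]
Put $D(\tau)=I(\tau-1)-I(\tau+1)\geq ce^{-\theta\tau}$. Differentiating \eqref{eq:slice} shows that $\dot\phi$ solves a linear elliptic equation with bounded coefficients and right-hand side $\dot f$. Interior estimates yield $\|\dot\phi\|^2+\|\ddot\phi\|^2\leq CD$, so $\|\nabla\mathcal F(\phi)\|^2\leq CD$.

Combining these inequalities with $I(\tau-1)\leq I(\tau)+D(\tau)$, we obtain $I(\tau-1)^{1-\vartheta}\leq CD(\tau)^{1/2}$. Consequently
\[I(\tau-1)^\vartheta-I(\tau+1)^\vartheta\geq\vartheta I(\tau-1)^{\vartheta-1}D(\tau)\geq cD(\tau)^{1/2}\geq c'\int_{\tau-1}^{\tau+1}\|\dot\phi\| .\]
Summing shows that $\phi$ converges as $\tau\to\infty$. All blow-ups are invariant along $L$, so they coincide. This proves (i).
\end{proof}

\section{A two-point estimate}

In this section $g_0\in X_+$ and $u=u^{g_0}$, and $x_0$ is a singular point of $u$ with a unique blow-up $U$. We first show that every Jacobi field of $U$ can be excited from $\partial\Omega$. The proof is a duality argument of Runge type, as in \cite{Lax}.

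\begin{lem}\label{lem:runge}
Let $\Phi$ be a Jacobi field of $U$ on $\R^n$. The distance in $L^2(B_1)$ from $\Phi$ to the space $\{v_k(x_0+r\,\cdot):k\in C^\infty(\partial\Omega)\}$ tends to $0$ as $r\to0$.
\end{lem}

\begin{proof}
We work with $\tilde u=u_{x_0,r}$ on $\tilde\Omega=(\Omega-x_0)/r$, and keep the notation $V,Q,\mathcal H,v_k$ for the rescaled objects. For $h\in L^2$ supported in $\overline{B_3}$, define $G_rh\in\mathcal H$ by $Q(G_rh,w)=\int hw$ for all $w\in\mathcal H$. On $B_3$ the potential $V$ is bounded below uniformly in $r$, so
\begin{equation}\label{eq:green}
\|G_rh\|_{L^2(B_3)}^2+Q(G_rh,G_rh)\leq C\|h\|_{L^2}^2 .
\end{equation}

\emph{Step 1}. Take $\zeta\in C^\infty_c(B_3)$ with $\zeta=1$ on $B_2$, and put $h=-2\nabla\zeta\cdot\nabla\Phi-\Phi\Delta\zeta$. By \eqref{eq:green} and Fatou's lemma, any subsequential limit $w$ of $G_rh$ in $L^2_{\rm loc}$ has finite energy with respect to $U$. Moreover $w-\zeta\Phi$ is a Jacobi field of $U$ on $\R^n$. All degrees are positive, so by \eqref{eq:expansion} such a field has finite energy only if it vanishes. Thus $G_rh\to\Phi$ in $L^2(B_1)$.

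The functions $h_\delta=h\,1_{\{U>\delta\}}$ converge to $h$ in $L^2$ as $\delta\to0$. By \eqref{eq:green}, it suffices to prove the following: for fixed $\delta$ and small $r$, the function $G_rh_\delta$ lies in the $L^2(B_1)$ closure of $\{v_k\}$.

\medskip

\emph{Step 2}. Let $\psi\in L^2(B_1)$ be orthogonal to all $v_k$, and let $w=G_r\psi$. For any smooth $\bar k$ supported near $\partial\tilde\Omega$, with boundary values $k$,
\[0=Q(w,v_k)=Q(w,\bar k)+\int\psi\,(v_k-\bar k)=Q(w,\bar k).\]
So $w$, extended by zero, solves $\Delta w=Vw$ across $\partial\tilde\Omega$, with a bounded potential. By unique continuation, $w$ vanishes on each component of $\{\tilde u>0\}\setminus\overline{B_1}$ that reaches $\partial\tilde\Omega$.

Take $r$ so small that $|\tilde u-U|<\delta/4$ on $\overline{B_3}$. Let $2\leq|p|\leq3$ and $U(p)>\delta$. As $\tilde u$ is subharmonic, the component of $\{\tilde u>\delta/2\}$ containing $p$ is not relatively compact in $\tilde\Omega$. It therefore contains a path from $p$ to a collar of $\partial\tilde\Omega$ in which $\tilde u>0$.

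On the part of this path inside $B_2$ we have $U>\delta/4$. Project that part radially onto $\partial B_2$. This does not decrease $U$, so the new path lies in $\{\tilde u>0\}\setminus\overline{B_1}$. Hence $w(p)=0$. We conclude that $\int\psi\,G_rh_\delta=\int wh_\delta=0$, as required.
\end{proof}

We consider two kinds of closed subsets of $X_+\times\Omega$. Both consist of pairs $(g,x)$ with $\operatorname{dist}(x,\partial\Omega)\geq\rho$, subject to one further condition:
\begin{align*}
Z(U',\eps',\rho):&\quad\|u^g_{x,r}-U'\|_{L^\infty(B_1)}\leq\eps'\ \text{ for all }r\leq\rho;\\
Z_*(\rho):&\quad\text{for some unit vector $e$, }\ |u^g(x+y)-P_e(y)|\leq|y|^{\beta+\theta_0/2}\ \text{ for all }|y|\leq\rho .
\end{align*}
Let $\mathcal Z$ be the countable family obtained by letting $\eps',\rho$ range over the positive rationals, and $U'$ over a countable dense set of cones.

The next result plays the role that the singular maximum principle has in \cite{BL}.

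\begin{Prop}\label{prop:two}
There exist a set $Z\in\mathcal Z$ containing $(g_0,x_0)$, a neighbourhood $\mathcal N$ of $(g_0,x_0)$, an integer $d$, a map $\xi:Z\cap\mathcal N\to\R^d$, a subspace $Y\subset C^\infty(\partial\Omega)$ of dimension $d+1$, and a constant $C$, such that
\[\|g-g'\|_\infty\leq C\,|\xi(g,x)-\xi(g',x')|\]
whenever $(g,x),(g',x')\in Z\cap\mathcal N$ and $g-g'\in Y$.
\end{Prop}

\begin{proof}
\emph{Step 1}. We choose $Z$, $d$, $\xi$, and an exponent $\kappa$ that is not a degree of $U$. We write $\eps$ for the constant of Lemma \ref{lem:three} for $\{U\}$ and $\kappa$.

Suppose that $U$ is of type (c). Let $d=n$ and $\xi(g,x)=x$, and let $R$ be the identity matrix. By Lemma \ref{lem:count} we can take $\kappa<\beta$ so that at least $n+1$ degrees are below $\kappa$. Since $u_{x_0,r}\to U$, there is a set $Z=Z(U',\eps',\rho)\in\mathcal Z$ that contains $(g_0,x_0)$ and satisfies $\eps'+\|U'-U\|_{L^\infty(B_1)}\leq\eps$.

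Suppose that $U=P_{e_0}$. Let $d=2n-1$ and $\kappa\in(\beta,\beta+\theta_0/2)$. At least $2n$ degrees are below $\kappa$. By Theorem \ref{thm:unique}(ii), $(g_0,x_0)\in Z=Z_*(\rho)$ for some rational $\rho$ with $\rho^{\theta_0/2}\leq\eps$. The vector $e$ in the definition of $Z$ is unique up to sign. The defining inequality passes to limits, so we may choose $e=e(g,x)$ with $e\to e_0$ as $(g,x)\to(g_0,x_0)$ in $Z$. Let $\xi(g,x)$ consist of $x$ and the projection of $e$ onto $e_0^\perp$. Let $R=R(e)$ be a rotation taking $e_0$ to $e$, depending smoothly on $e$ near $e_0$, with $R(e_0)$ the identity.

In both cases, for $(g,x)\in Z$ near $(g_0,x_0)$, the solution $u^g(x+R\,\cdot)$ is within $\eps$ of $U$ at all scales $r\leq\rho$. The difference $w$ of two such solutions is $O(|y|^\beta)$ in the first case and $O(|y|^{\beta+\theta_0/2})$ in the second. In either case it is $o(|y|^\kappa)$, and Lemma \ref{lem:three} gives
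\begin{equation}\label{eq:fast}
\|w\|_{r/2}\leq2^{-\kappa}\|w\|_r\qquad\text{for all }r\leq\rho .
\end{equation}

\emph{Step 2}. Let $\Phi_1,\dots,\Phi_{d+1}$ be independent homogeneous Jacobi fields of $U$ with degrees below $\kappa$. By \eqref{eq:expansion}, every non-trivial combination $\Phi$ of them satisfies $\|\Phi\|_{1/2}>2^{-\kappa}\|\Phi\|_1$. This property persists under small perturbations of the $\Phi_i$ in $L^2(B_1)$.

By Lemma \ref{lem:runge}, we can therefore fix $r<\rho$ and a space $Y\subset C^\infty(\partial\Omega)$ of dimension $d+1$ such that
\begin{equation}\label{eq:slow}
\|v_k(x_0+\cdot)\|_{r/2}>2^{-\kappa}\|v_k(x_0+\cdot)\|_r\qquad\text{for all }k\in Y\setminus\{0\}.
\end{equation}

\emph{Step 3}. Suppose that the estimate fails for every $\mathcal N$ and $C$. Then there are $(g_j,x_j)$ and $(g_j',x_j')$ in $Z$, both converging to $(g_0,x_0)$, with
\[g_j-g_j'=s_jk_j,\qquad k_j\in Y,\quad\|k_j\|_\infty=1,\quad s_j>0,\qquad|x_j-x_j'|+|R_j-R_j'|=o(s_j).\]
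We may assume that $k_j\to k\in Y\setminus\{0\}$. The solutions are uniformly Lipschitz on compact subsets of $\Omega$. Hence, uniformly for $y\in B_r$,
\[\frac{u^{g_j}(x_j+R_jy)-u^{g_j'}(x_j'+R_j'y)}{s_j}=\frac{u^{g_j}-u^{g_j'}}{s_j}(x_j+R_jy)+o(1).\]
By Lemma \ref{lem:lin}, the right-hand side converges in $L^2(B_r)$ to $v_k(x_0+y)$. The left-hand side satisfies \eqref{eq:fast} at our fixed scale $r$, so its limit does too. This contradicts \eqref{eq:slow}.
\end{proof}

\section{Generic regularity}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix a countable base of open sets of $X_+$. Let $x_0$ be a singular point of $u^{g_0}$ with a unique blow-up, and apply Proposition \ref{prop:two}. After shrinking, we may assume that $\mathcal N=O\times K$, where $O$ belongs to the base and $K\subset\Omega$ is a closed ball with rational centre and radius. The set
\[A(Z,O,K)=\{g\in O:(g,x)\in Z\text{ for some }x\in K\}\]
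contains $g_0$, and it is closed in $O$ because $K$ is compact.

Consider any translate $g_1+Y$. By Proposition \ref{prop:two}, its intersection with $A(Z,O,K)$ is the image of a subset of $\R^d$ under a Lipschitz map. Since $\dim Y=d+1$, this intersection has Lebesgue measure zero. Normalised Lebesgue measure on a ball of $Y$ thus shows that $A(Z,O,K)$ is shy. Being closed in $O$, this set is also nowhere dense.

There are only countably many triples $(Z,O,K)$. The union of the sets $A(Z,O,K)$ obtained in this way is therefore meagre and shy, and it contains every $g_0$ as above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal B$ be the set of $g\in X_+$ for which $u^g$ has a singular point. Suppose that $g_j\to g$ in $X_+$ and that $x_j$ is a singular point of $u^{g_j}$. Since $g>0$, a subsequence of $x_j$ converges to some $x\in\Omega$. By the lower bound in (A), $x$ is a free boundary point of $u^g$.

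If $x$ were regular, then for some $r>0$ and all large $j$ the function $u^{g_j}_{x,r}$ would satisfy the hypothesis of (C). Then $x_j$ would be regular for large $j$, a contradiction. So $\mathcal B$ is closed in $X_+$.

By Theorems \ref{thm:unique}(i) and \ref{thm:general}, $\mathcal B$ is shy, and hence nowhere dense. If $g\notin\mathcal B$, the free boundary of $u^g$ is compact and consists of regular points, so it is a $C^\infty$ hypersurface by (C).
\end{proof}

\end{document}
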